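# Mapping class groups of orientable 3-manifolds are residually finite and virtually of type F

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of every compact orientable 3-manifold is residually finite and has a finite-index subgroup with a finite classifying space. This settles the orientable case of McCullough's Virtual Geometric Finiteness Conjecture (Kirby's Problem 3.49). Brendle, Broaddus and Putman detect nonseparating sphere twists with a crossed homomorphism built from a framing. We construct a nonabelian refinement of it that detects every nontrivial product of separating twists in a finite quotient.

## 1. Introduction

Let $\mathcal H(M)$ be the group of isotopy classes of homeomorphisms of a compact 3-manifold $M$. The boundary is not required to be fixed. A group has *type F* if it has a finite classifying space, and is *VF* if some finite-index subgroup has type F.

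McCullough's *Virtual Geometric Finiteness Conjecture* [Ki, Problem 3.49] makes three successively stronger assertions: $\mathcal H(M)$ is virtually torsion-free, it has finite virtual cohomological dimension, and it is VF. For orientable $M$, the twists about embedded spheres generate a finite normal subgroup $\mathcal R(M)$ [M90]. The same problem asks, as a preliminary question, whether some finite-index subgroup meets $\mathcal R(M)$ trivially.

### Previous results

- McCullough [M91] proved the conjecture for Haken manifolds, with compressible boundary allowed. Using geometrization, Hong and McCullough [HoM] proved six of the seven conjectures in Problem 3.49 for orientable manifolds. They obtained this remaining one only in some cases. It is known for all irreducible orientable manifolds.
- For reducible orientable $M$, the group $\mathcal H(M)$ is finitely presented [HM]. Boyd, Bregman and Steinebrunner proved that $B\mathrm{Diff}(M)$ has finite type and related it to the prime summands [BBS1, BBS2]. See [B+] for a survey.
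- The group $\mathrm{Out}(\pi_1M)$ is residually finite [AMS]. Guirardel and Levitt [GL] give criteria for the outer automorphism group of a free product to be VF.
- For connected sums of copies of $S^1\times S^2$, Brendle, Broaddus and Putman [BBP] split the extension by $\mathcal R(M)$. Their invariant vanishes on separating twists, which are nontrivial in most other connected sums [CT].

Results on $\mathrm{Out}(\pi_1M)$ do not pass formally to $\mathcal H(M)$, because an extension with finite kernel can destroy residual finiteness and virtual torsion-freeness. Residual finiteness does fail for some mapping class groups in high dimensions [KR]. To my knowledge, both properties were open for general closed orientable 3-manifolds.

### New results

**Theorem A.** *For every compact orientable 3-manifold $M$, the group $\mathcal H(M)$ is residually finite and VF.*

**Corollary B.** *Some finite-index subgroup of $\mathcal H(M)$ meets $\mathcal R(M)$ trivially.*

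**Theorem C.** *Let $M$ be compact, connected and orientable, with no spheres in its boundary, and let $D\subset\operatorname{int}M$ be a ball. Then $\pi_0\mathrm{Diff}(M\text{ rel }D)$ is residually finite and VF.*

For closed $M$, Giulini [Gi] expected the residual finiteness in Theorem C but knew no argument when the twist extension does not split. Nonorientable manifolds are not treated here.

The proof has three main steps. Section 3 uses Wu's formula to show that the twist around a fixed ball in an irreducible manifold, when nontrivial, survives in a finite quotient. Sections 4 and 5 use a framing, as in [BBP], to transfer these quotients to crossed homomorphisms for a connected sum. Section 6 deduces residual finiteness, and then obtains VF from the outer space of a free product.

## 2. Preliminaries

### 2.1 Group theory

Call an element of a group *detectable* if it lies outside some finite-index subgroup. Call a group *tame* if it has finitely many conjugacy classes of elements of prime order and all its torsion-free finite-index subgroups have type F. Finite groups, groups of type F, and finite-index subgroups of tame groups are tame.

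**Lemma 2.1.**

(a) *If $K$ acts on a contractible polyhedral complex with finitely many orbits of cells and tame cell stabilizers, then $K$ is tame. In particular, finitely generated virtually abelian groups are tame.*

(b) *If $\Gamma$ is residually finite, $K\lhd\Gamma$ is tame, and $\Gamma/K$ is VF, then $\Gamma$ is VF.*

*Proof.* (a) Subdivide so that stabilizers fix cells pointwise. A group of prime order cannot act freely on a finite-dimensional contractible complex. So each element of prime order is conjugate into one of finitely many stabilizers. A torsion-free finite-index subgroup acts with finitely many orbits and with stabilizers of type F, so it has type F [Ge, §7.3]. For the last assertion, use a proper cocompact action on a Euclidean space.

(b) Choose a finite-index normal subgroup of $\Gamma$ avoiding representatives of the prime-order classes of $K$. It meets $K$ in a torsion-free group, which has type F. Intersect it with the preimage of a finite-index subgroup of $\Gamma/K$ of type F. The result is an extension of groups of type F, so it has type F. ∎

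The next lemma is standard.

**Lemma 2.2.** *Let $L$ be a closed orientable surface group of genus at least 2, or a free product of two nontrivial finitely generated residually finite groups. Every finite-index subgroup $L_0$ contains a finite-index characteristic subgroup $L_1$ of $L$ such that each element of $L$ that is central modulo $L_1$ lies in $L_0$.*

*Proof.* We may shrink $L_0$, so take it characteristic. If $L$ is infinite dihedral, with translation subgroup $\langle\tau\rangle$, take $L_0=\langle\tau^k\rangle$ with $k\ge2$ and $L_1=\langle\tau^{2k}\rangle$.

Otherwise let $\Lambda$ be the quotient by $L_0$ of the universal cover of the surface, or of the Bass–Serre tree. In the second case, shrink $L_0$ so that the two factors have images of orders $a\ge2$ and $b\ge3$ in $L/L_0$. Then $\chi(\Lambda)=[L:L_0](1/a+1/b-1)$. So $\chi(\Lambda)<0$ in both cases.

A nontrivial element of $L/L_0$ has nonnegative Lefschetz number on $\Lambda$: it has no fixed point in the first case and preserves no edge in the second. Hence it acts nontrivially on $H_1(\Lambda;\mathbb Z)$, and by Minkowski's lemma on $H_1(\Lambda;\mathbb F_3)$. The latter is an equivariant quotient of $L_0/L_1$, where $L_1=[L_0,L_0]L_0^3$. So no element outside $L_0$ is central modulo $L_1$. ∎

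### 2.2 Frames and pushing

Let $M$ be compact, connected and oriented. Fix a ball $D\subset\operatorname{int}M$ with centre $x$, and an oriented frame $e$ at $x$. Put
$$\mathrm{Mod}(M)=\pi_0\mathrm{Diff}^+(M),\quad \mathrm{Mod}(M,x)=\pi_0\mathrm{Diff}^+(M,x),\quad A(M)=\pi_0\mathrm{Diff}(M\text{ rel }D).$$
By the theorems of Cerf and Hatcher [Ha], homeomorphisms give the same groups. The group $A(M)$ is also $\pi_0$ of the stabilizer of $e$.

Write $\pi=\pi_1(M,x)$ and $\pi^{\rm fr}=\pi_1(\mathrm{Fr}M,e)$, where $\mathrm{Fr}M$ is the oriented frame bundle. Let $\zeta\in\pi^{\rm fr}$ be the class of the nontrivial loop in the fibre. Evaluation at $e$ gives an exact sequence
$$\pi^{\rm fr}\xrightarrow{\ p\ }A(M)\longrightarrow\mathrm{Mod}(M)\longrightarrow1.\tag{1}$$
We normalize the pushing homomorphism $p$ so that $p(w)$ acts on $\pi^{\rm fr}$ as conjugation by $w$. For $a\in A(M)$ we have
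$$a\,p(w)\,a^{-1}=p(a_*w).\tag{2}$$
The element $z=p(\zeta)$ is the twist about a sphere parallel to $\partial D$. It is central, $z^2=1$, and $A(M)/\langle z\rangle=\mathrm{Mod}(M,x)$.

A trivialization of $TM$ equal to $e$ at $x$ identifies $\pi^{\rm fr}$ with $\pi\times\langle\zeta\rangle$. In these coordinates
$$a_*(\gamma,1)=\big(a_*\gamma,\ \zeta^{\mathfrak T(a)(\gamma)}\big),$$
where $\mathfrak T:\mathrm{Mod}(M)\to H^1(M;\mathbb F_2)$ is the *twisting crossed homomorphism* of [BBP]. Its kernel is a subgroup of finite index. Its value on a sphere twist is the mod 2 intersection number with the sphere [BBP, Lemma 5.1]. The proofs are unchanged when $M$ has boundary. In particular, separating twists act trivially on $\pi^{\rm fr}$.

Evaluation at $x$ gives the *trace* $\pi_1\mathrm{Diff}^+(M)\to\pi$, whose image is central. If the image is the whole centre $Z(\pi)$, the evaluation sequence gives
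$$1\to\pi/Z(\pi)\to\mathrm{Mod}(M,x)\to\mathrm{Mod}(M)\to1,\qquad \mathrm{Mod}(M,x)\hookrightarrow\mathrm{Aut}(\pi)\times\mathrm{Mod}(M).\tag{3}$$

The groups $\pi$, $\mathrm{Aut}(\pi)$ and $\mathrm{Out}(\pi)$ are residually finite. For $\pi$ this is Hempel's theorem together with geometrization [AFW], for $\mathrm{Aut}(\pi)$ it follows by Baumslag's theorem, and for $\mathrm{Out}(\pi)$ it is proved in [AMS].

### 2.3 Known facts about irreducible manifolds

In this subsection and in Section 3, $P$ is compact, connected, oriented and irreducible, and is neither $S^3$ nor a ball. Put $G=\pi_1P$. By geometrization, $P$ is a spherical space form or is aspherical. We use the following facts.

**(I1)** The interior of the universal cover $\widetilde P$ is $S^3$ or $\mathbb R^3$ ([Wa, Theorem 8.1] and geometrization). Each component of $\partial\widetilde P$ is noncompact, because each component of $\partial P$ has nonzero image in $H_1(P;\mathbb Q)$.

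**(I2)** $\mathrm{Mod}(P)$ is VF if $P$ is Haken, which includes the case $\partial P\ne\emptyset$ [M91]. Otherwise it is finite [HoM].

**(I3)** Suppose $G$ is infinite and $Z(G)\ne1$. Then either $P$ is $S^1\times D^2$, $T^2\times I$ or $T^3$, or $P$ is Seifert fibred by a circle action whose regular orbit generates $Z(G)$. In the last case $G/Z(G)$ is the group of the base orbifold. This is the Seifert fibre space theorem combined with the standard description of Seifert groups [AFW, Sc].

**(I4)** The fundamental group $L$ of a closed orientable aspherical surface or 3-manifold is good in Serre's sense (see [WZ, Ag, AFW]). In particular,
$$\varinjlim H^*(L/L_0;\mathbb F_2)\longrightarrow H^*(L;\mathbb F_2)$$
is an isomorphism, where $L_0$ runs over the characteristic finite-index subgroups.

**Lemma 2.3.**

(a) *Every element of $Z(G)$ is a trace, so (3) holds for $P$.*

(b) *If $G_1,\dots,G_n$ are groups of such manifolds and $d_i\ge1$, then $\prod_i\big(G_i^{d_i}/Z(G_i)\big)$ is tame. Here each centre is embedded diagonally.*

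*Proof.* (a) For infinite $G$, use the circle and torus actions in (I3). For finite $G$, write $P=S^3/G$ with $G<U(2)$ [Sc]. If $G$ is abelian, it lies in a maximal torus. Otherwise $Z(G)$ consists of scalars. In either case $Z(G)$ lies in a connected group commuting with $G$, and paths in that group give the required loops of diffeomorphisms.

(b) Each $G_i/Z(G_i)$ acts on a contractible complex $X_i$ with finite stabilizers and finitely many orbits. Take a point if this group is finite, and otherwise the universal cover of the manifold or of the base orbifold in (I3). The group in question acts on $\prod X_i^{d_i}$ with finitely many orbits and finitely generated virtually abelian stabilizers. Apply Lemma 2.1(a). ∎

## 3. Finite quotients in the irreducible case

**Proposition 3.1.** *$\mathrm{Mod}(P)$ is residually finite.*

*Proof.* By (I2) we may assume $P$ is Haken. Surface mapping class groups are residually finite [Gr]. So it suffices to show that
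$$\mathrm{Mod}(P)\to\mathrm{Out}(G)\times\pi_0\mathrm{Diff}(\partial P)$$
is injective. Represent an element of the kernel by $f$ with $f|_{\partial P}=\mathrm{id}$. Choose a lift $\tilde f$ commuting with $G$. Since $\widetilde P$ is contractible, $\tilde f$ is equivariantly homotopic to the identity.

Let $\widetilde F$ be a component of $\partial\widetilde P$, covering $F\subset\partial P$, and let $H$ be its stabilizer. On $\widetilde F$ the map $\tilde f$ agrees with some $c\in G$, and $c$ centralizes $H$. The compact boundary components $\widetilde F/H$ and $c\widetilde F/H$ of $\widetilde P/H$ are homologous with their boundary orientations. If they were distinct, an arc joining them would meet them with opposite signs. So they coincide, and $c\in Z(H)$.

By the loop theorem, $H$ is the group of a compression body with outer boundary $F$. If $F$ has genus at least 2, then $H$ is $\pi_1F$ or a nontrivial free product, so $c=1$. If $F$ is a torus, compose $f$ with the diffeomorphism of a collar given by a loop of translations of $F$ with trace $c^{-1}$. This makes $c=1$ without changing $f|_{\partial P}$ or the class of $f$ in $\mathrm{Mod}(P)$.

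Now $\tilde f$ is the identity on $\partial\widetilde P$. Hence $f$ is homotopic to the identity relative to $\partial P$. By Waldhausen [Wa, Theorem 7.1], it is isotopic to the identity. ∎

**Proposition 3.2.** *If $z\ne1$ in $A(P)$, then $z$ is detectable.*

*Proof.* If $G$ is finite, then $A(P)$ is finite by (1) and (I2). If $P$ is a solid torus, put $x$ on the core. Rotation about the core then shows that $z=1$.

If $P$ is any other manifold with nonempty toral boundary, its boundary is incompressible and its double $2P$ is aspherical. Doubling homeomorphisms gives a homomorphism $A(P)\to A(2P)$. It sends $z$ to $z$, since the mirror twist is supported in a ball disjoint from $D$.

It therefore suffices to find a finite-index subgroup not containing $z$ in two cases:

- (a) $P$ is closed and aspherical. Put $F=P$ and $d=3$.
- (b) $\partial P$ has a component $F$ of genus at least 2. Put $d=2$.

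All cohomology in this proof has coefficients in $\mathbb F_2$.

*Step 1: a finite-index subgroup.* Let $L=\pi_1F$. By (I4), there are a characteristic finite quotient $Q=L/L_0$ and a class $u\in H^d(Q)$ that pulls back to the generator of $H^d(F)$. The class $Sq^2u$ pulls back to $H^{d+2}(F)=0$. By (I4) again, after shrinking $L_0$ we may assume
$$Sq^2u=0\quad\text{in }H^{d+2}(Q).$$
In case (b), also choose $L_1\le L_0$ as in Lemma 2.2.

Let $\mathcal D\le\mathrm{Diff}^+(P,x)$ consist of the diffeomorphisms that act trivially on $H^1(\mathrm{Fr}P)$ and satisfy one further condition. In case (a) they act trivially on $Q$. In case (b) they preserve $F$ and induce an inner automorphism of $L/L_1$. Then $\mathcal D$ is a union of components and has finite index.

The derivative at $x$ is a homomorphism $\mathcal D\to GL_3^+(\mathbb R)$. It defines an oriented vector bundle $W$ over $B\mathcal D$.

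*Step 2: $w_2(W)=0$.* Suppose not. Then there is a map from a closed connected surface $\Sigma$ to $B\mathcal D$ under which $w_2(W)$ pulls back to the generator $\omega\in H^2(\Sigma)$. Let $\rho:E\to\Sigma$ be the associated smooth $P$-bundle, $s$ the section given by $x$, and $V$ the vertical tangent bundle. Thus $w_2(s^*V)=\omega$.

A framing of $P$ gives a class $\xi\in H^1(\mathrm{Fr}P)$ with $\xi(\zeta)=1$. It is invariant under monodromy, so it has a transgression in the bundle $\mathrm{Fr}P\to\mathrm{Fr}V\to\Sigma$. By naturality for the subbundle $\mathrm{Fr}(s^*V)\to\Sigma$, this transgression is $w_2(s^*V)=\omega$. So $\omega$ pulls back to zero on $\mathrm{Fr}V$.

The kernel of $H^2(E)\to H^2(\mathrm{Fr}V)$ is spanned by $w_2(V)$. Also $\rho^*\omega\ne0$, because $\rho$ has a section. Therefore
$$w_2(V)=\rho^*\omega.\tag{4}$$

Let $E'\subset E$ be the subbundle with fibre $F$. It is a closed $(d+2)$-manifold. We claim that $L\to Q$ extends to $\pi_1E'$. In case (a), $\pi_1E'=L\rtimes\pi_1\Sigma$, and $\pi_1\Sigma$ acts trivially on $Q$. In case (b), $L$ is centreless, so it injects in $\pi_1E'$, and conjugation gives the extension
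$$\pi_1E'\to\mathrm{Inn}(L/L_1)=(L/L_1)/Z(L/L_1)\to Q.$$
Pulling back $u$ gives $U\in H^d(E')$ with $\langle U,[F]\rangle=1$ and $Sq^2U=0$.

The bundle $TE'$ is stably isomorphic to $(V\oplus\rho^*T\Sigma)|_{E'}$. We have $w_1(V)=0$ and $w_2(\Sigma)=w_1(\Sigma)^2$. So the Wu class $v_2(E')=w_2(E')+w_1(E')^2$ is the restriction of $w_2(V)$. Wu's formula and (4) give
$$0=\langle Sq^2U,[E']\rangle=\langle\rho^*\omega\smile U,[E']\rangle=\langle U,[F]\rangle=1,$$
a contradiction.

*Step 3: conclusion.* The frame bundle of $W$ is a classifying space for the stabilizer of $e$ in $\mathcal D$. Its fundamental group is a finite-index subgroup $A'\le A(P)$, and the loop in its fibre represents $z$. By Step 2, $W$ has a spin structure. This is a homomorphism $A'\to\mathbb Z/2$ that is nonzero on $z$. Its kernel is the required subgroup. ∎

## 4. Connected sums

In Sections 4 and 5,
$$M=P_1\#\cdots\#P_n\#(S^1\times S^2)^{\#g},\qquad n+g\ge2,$$
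with each $P_i$ as in §2.3. A *holed sphere* is $S^3$ with the interiors of finitely many disjoint balls removed.

Choose disjoint spheres $S_1,\dots,S_n,S'_1,\dots,S'_g$ that cut $M$ into a holed sphere $C$ and once-punctured copies $P_i^\circ$ of the $P_i$. Here $S_i$ cuts off $P_i^\circ$, and the $S'_k$ are nonseparating. Put $D$ in $\operatorname{int}C$. Then
$$\pi=G_1*\cdots*G_n*\langle x_1\rangle*\cdots*\langle x_g\rangle,\qquad G_i=\pi_1P_i.$$
Each of these factors is its own normalizer.

Let $t_i$ and $u_k$ be the twists about $S_i$ and $S'_k$. They commute and have order at most 2, so they generate a finite subgroup $R\le\mathrm{Mod}(M)$. We use three known facts.

**(S1)** $\mathrm{Mod}(M)$ is generated by diffeomorphisms that are the identity on $C$, slides, spins of $S^1\times S^2$ summands, and interchanges of summands [M86, M90]. Hence it permutes the conjugacy classes of the $G_i$. Let $\mathrm{Mod}^0(M)$ be the finite-index subgroup preserving each class.

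**(S2)** An orientation-preserving diffeomorphism inducing an inner automorphism of $\pi$ can be isotoped to preserve each member of a given system of disjoint, essential, pairwise nonparallel spheres. This is due to Laudenbach [La]; see [HW, Appendix].

**(S3)** The mapping class group of a holed sphere relative to its boundary is generated by the boundary twists, and their product is trivial [HW; BBP, Lemma 2.5 and Remark 2.6].

Apply (S3) to $C\setminus\operatorname{int}D$. Each $u_k$ occurs twice, so
$$t_1\cdots t_n=z\ \text{ in }A(M),\qquad t_1\cdots t_n=1\ \text{ in }\mathrm{Mod}(M).\tag{5}$$

### 4.1 Projecting to a summand

Let $Y_i$ be a regular neighbourhood of the union of $P_i^\circ$, $D$, and an arc in $C$ joining them. Its frontier is a sphere. Identify $P_i$ with $Y_i$ capped off by a ball $B$, so that $D\subset P_i$.

The closure of $P_i\setminus P_i^\circ$ is a ball containing $D$. So $A(P_i)$ is also the mapping class group of $P_i^\circ$ relative to $S_i$. Extension by the identity defines
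$$\iota_i:A(P_i)\to A(M),\qquad \iota_i(z)=t_i.$$
The class $\iota_i(a)$ acts as $a_*$ on $G_i$ and as the identity on the other factors.

Put $G_i^{\rm fr}=\pi_1\mathrm{Fr}Y_i=\pi_1\mathrm{Fr}P_i$. This is the preimage of $G_i$ in $\pi^{\rm fr}$. Let $A(M)_i=\{a\in A(M):a_*G_i=G_i\}$.

**Proposition 4.1.** *There is a homomorphism $\Phi_i:A(M)_i\to A(P_i)$ such that:*

(a) *$\Phi_i\iota_i=\mathrm{id}$, and $\Phi_i$ kills each $u_k$ and the image of $\iota_j$ for $j\ne i$;*

(b) *$\Phi_i(p(w))=p(w)$ for $w\in G_i^{\rm fr}$;*

(c) *$\Phi_i(a)$ acts on $G_i$ as $a_*$ does.*

*Proof.* The cover of $M$ corresponding to $G_i$ has the form $Y_i\cup_SN$, where $S$ is the frontier sphere of a lifted copy of $Y_i$. The manifold $N$ is assembled along spheres, in the pattern of a tree, from holed spheres and universal covers of the $P_j^\circ$. By (I1), $S$ is its only compact boundary component. Delete all noncompact boundary components of the cover, and call the result $X=Y_i\cup_SN'$.

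We claim that $P_i$ is the end compactification of $X$. By (I1), each piece of $N'$ is $S^3$ or $\mathbb R^3$ with a locally finite family of disjoint open balls removed. Every compact subset of such a piece lies in a holed sphere inside it. A finite tree of holed spheres, glued along boundary spheres, is again a holed sphere. So $N'$ is exhausted by holed spheres $N_1\subset N_2\subset\cdots$, each containing $S$ and lying in the relative interior of the next.

The closure of $N_{k+1}\setminus N_k$ is a disjoint union of holed spheres, each meeting $N_k$ in one sphere. We can therefore embed the $N_k$ successively in $B$, extending the identity of $S$, so that $B\setminus N_k$ is a union of balls of diameter less than $1/k$. This identifies $X$ with the complement in $P_i$ of a compact totally disconnected set. The points of that set correspond to nested sequences of these balls, and hence to the ends of $X$. The claim follows.

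A diffeomorphism $f$ of $M$ that fixes $D$ and preserves $G_i$ has a unique lift to the cover fixing $D$. The lift preserves $X$, so it extends to a homeomorphism of $P_i$. An isotopy of $f$ relative to $D$ lifts to a proper isotopy of $X$, which extends continuously over the ends. This defines a homomorphism
$$\Phi_i:A(M)_i\to\pi_0\mathrm{Homeo}(P_i\text{ rel }D)=A(P_i).$$

Suppose $f$ preserves $Y_i$ and fixes its frontier pointwise. The Alexander trick in $B$ gives $\Phi_i[f]=[f|_{Y_i}\cup\mathrm{id}_B]$. This proves (a) and (b). Part (c) holds because $Y_i\to X\to P_i$ induce isomorphisms on $\pi_1$. ∎

The map $A(M)_i\to\mathrm{Mod}(M)$ has image the stabilizer of the conjugacy class of $G_i$. Its kernel is $p(G_i^{\rm fr})$, since $G_i$ is its own normalizer. By (b), the maps $\Phi_i$ induce a homomorphism
$$\Psi=(\Psi_i):\mathrm{Mod}^0(M)\to\prod_i\mathrm{Mod}(P_i),$$
which is onto by (a). A homomorphism of this kind is obtained by other means in [BBS2]. We need the maps $\Phi_i$ because they retain the twist $z$.

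### 4.2 The kernel of $\Psi$

Let $O\le\mathrm{Out}(\pi)$ consist of the classes of automorphisms that restrict on each $G_i$ to conjugation by some element of $\pi$.

**Proposition 4.2.** *The map $\ker\Psi\to\mathrm{Out}(\pi)$ has kernel $R$ and image $O$.*

*Proof. The kernel.* It contains $R$ by Proposition 4.1(a). Conversely, let $f$ represent an element of the kernel. By (S2), we may assume $f$ preserves each $S_i$ and $S'_k$. When $(n,g)=(2,0)$, apply (S2) to $S_1$ alone and treat $C$ as a collar.

The map $f$ preserves the sides of $S_i$, since they carry nonconjugate subgroups. It preserves the sides of $S'_k$, since it acts trivially on $H^1(M;\mathbb Z)$. So we can isotope $f$ to be the identity near all these spheres. By (S3), its class is the image of $r\prod_i\iota_i(a_i)$, where $r$ is a product of the $t_i$ and $u_k$, and $a_i\in A(P_i)$.

This element induces an inner automorphism that preserves every free factor. There are at least two factors, and each is its own normalizer, so the automorphism is the identity. Thus $a_i$ acts trivially on $G_i$. Its image in $\mathrm{Mod}(P_i)$ is $\Psi_i[f]=1$. By Lemma 2.3(a) and (3), $a_i\in\langle z\rangle$. Hence $[f]\in R$.

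*The image.* It lies in $O$ by Proposition 4.1(c). The group $O$ is generated by the following moves:

- conjugate one $G_i$ by an element of any one factor, possibly $G_i$ itself;
- multiply one $x_k$, on the left or right, by an element of another factor;
- invert one $x_k$.

If the $G_i$ are freely indecomposable and not infinite cyclic, this follows from Fouxe-Rabinovitch [FR]. Every automorphism is then a product of these moves and an automorphism that permutes the $G_i$ and fixes the $x_k$. For a class in $O$, this last automorphism preserves each $G_i$ and is inner on it.

In general, replace each $G_i$ by the indecomposable group $G_i\times\mathbb Z/2$. An automorphism representing an element of $O$ extends to the larger free product, using the same conjugators. Factor the extension into moves, and then kill the added groups $\mathbb Z/2$.

Each move is induced by a slide, a spin, or a class $\iota_i(p(w))$. So each $\alpha\in O$ is induced by some $f\in\mathrm{Mod}^0(M)$. For each $i$, choose a lift of $f$ to $A(M)$ acting as the identity on $G_i$, and let $a_i$ be its image under $\Phi_i$. Then $\iota_i(a_i)$ acts trivially on $\pi$. Hence $f\prod_i\iota_i(a_i)^{-1}$ lies in $\ker\Psi$ and induces $\alpha$. ∎

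## 5. A crossed homomorphism that detects separating twists

**Theorem 5.1.** *Every nontrivial element of $R$ is detectable in $\mathrm{Mod}(M)$. If $z\neq1$ in $A(M)$, then $z$ is detectable in $A(M)$.*

*Proof.* Let $J$ be the set of $i$ such that $z\ne1$ in $A(P_i)$. For $i\notin J$ we have $t_i=\iota_i(z)=1$. For $i\in J$, Proposition 3.2 gives a surjection $q_i:A(P_i)\to Q_i$ onto a finite group in which $z_i=q_i(z)$ is a central element of order 2.

*Step 1: the construction.* Fix a framing of $M$, so that $\pi^{\rm fr}=\pi\times\langle\zeta\rangle$. Killing the other free factors defines a retraction $r_i:\pi^{\rm fr}\to G_i^{\rm fr}$. For $i\in J$, let $\lambda_i$ be the composite
$$\pi^{\rm fr}\xrightarrow{r_i}G_i^{\rm fr}\xrightarrow{p}A(P_i)\xrightarrow{q_i}Q_i.$$
Then $\lambda_i(\zeta)=z_i$.

Let $A_1\le A(M)$ consist of the elements $a$ that map into $\mathrm{Mod}^0(M)$ and satisfy $\lambda_i\circ a_*=\lambda_i$ for all $i\in J$. It has finite index, because each set $\mathrm{Hom}(\pi^{\rm fr},Q_i)$ is finite. It contains every $t_j$, because separating twists act trivially on $\pi^{\rm fr}$.

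For $a\in A_1$, choose $w\in\pi^{\rm fr}$ with $a_*G_i^{\rm fr}=wG_i^{\rm fr}w^{-1}$, and define
$$\theta_i(a)=\lambda_i(w)\cdot q_i\Phi_i\big(p(w)^{-1}a\big)\in Q_i.$$
Any other choice has the form $wh$ with $h\in G_i^{\rm fr}$. By Proposition 4.1(b), $q_i\Phi_i(p(h))=\lambda_i(h)$. So $\theta_i(a)$ does not depend on the choice.

Let $a,b\in A_1$ have conjugators $w,v$. Then $a_*(v)w$ is a conjugator for $ab$, and (2) gives
$$p\big(a_*(v)w\big)^{-1}ab=\big(p(w)^{-1}a\big)\big(p(v)^{-1}b\big).$$
Since $\lambda_i(a_*v)=\lambda_i(v)$, we obtain the crossed identity
$$\theta_i(ab)=\lambda_i(v)\,\theta_i(a)\,\lambda_i(v)^{-1}\cdot\theta_i(b).\tag{6}$$
The definition and Proposition 4.1(a) also give
$$\theta_i(t_j)=z_i^{\delta_{ij}},\qquad\theta_i(p(w))=\lambda_i(w)\ \text{ whenever }p(w)\in A_1.\tag{7}$$

*Step 2: passing to a homomorphism.* If $\theta_i(a)$ lies in the central subgroup $\langle z_i\rangle$, then (6) reads $\theta_i(ab)=\theta_i(a)\theta_i(b)$ for all $b\in A_1$. So $\theta_i^{-1}\langle z_i\rangle$ is a subgroup, and $\theta_i$ is a homomorphism on it.

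This subgroup has finite index. Indeed, if $\theta_i(c)=\theta_i(b)$, then (6) with $a=cb^{-1}$ gives $\theta_i(cb^{-1})=1$.

Intersecting over $i\in J$ gives a finite-index subgroup $A_2\le A_1$ and a homomorphism
$$\theta=(\theta_i):A_2\to\mathbb F_2^J.$$
By (7), $A_2$ contains every $t_j$, and $\theta(t_j)$ is the $j$th basis vector for $j\in J$. Write $\mathbf 1=(1,\dots,1)$. By (5), $\theta(z)=\mathbf 1$, and $z\ne1$ forces $J\ne\emptyset$. This proves the second assertion of the theorem.

*Step 3: forgetting the ball.* Let
$$L_0=\{\gamma\in\pi:\lambda_i(\gamma,1)=1\text{ for all }i\in J\},$$
and choose $L_1\le L_0$ by Lemma 2.2. Let $A_3\le A_2$ be the finite-index subgroup acting trivially on $\pi/L_1$. It contains every $t_j$.

Suppose $p(\gamma,\zeta^\epsilon)\in A_3$. Then $\gamma$ is central modulo $L_1$, so $\gamma\in L_0$. By (7), $\theta$ takes the value $\epsilon\mathbf 1$ on this element. By (1), $\theta$ therefore descends to a homomorphism
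$$\bar\theta:\Delta\to\mathbb F_2^J/\langle\mathbf 1\rangle,$$
where $\Delta$ is the image of $A_3$ in $\mathrm{Mod}(M)$. The subgroup $\Delta$ has finite index.

*Step 4: detection.* Write a nontrivial $t\in R$ as $\prod_{i\in I}t_i\prod_{k\in I'}u_k$ with $I\subset J$. If $I'\ne\emptyset$, then $t\notin\ker\mathfrak T$. If $I'=\emptyset$, then $I\neq\emptyset$, and $I\ne J$ by (5). So $t\notin\ker\bar\theta$. Both kernels have finite index in $\mathrm{Mod}(M)$. ∎

## 6. Proofs of the main theorems

Both residual finiteness and VF pass to finite products and to overgroups of finite index. So it suffices to prove Theorem A for $\mathrm{Mod}(M)$ with $M$ connected. In Steps 1–3, assume that $\partial M$ contains no spheres.

If $M$ is $S^3$ or $S^1\times S^2$, then $\mathrm{Mod}(M)$ is finite (Cerf and Gluck; see [BBP]). For other prime $M$, it is residually finite and VF by Proposition 3.1 and (I2). So in Steps 1 and 2 we take $M$ as in Section 4.

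**Step 1: $\mathrm{Mod}(M)$ is residually finite.** By Proposition 4.2, the homomorphism
$$\mathrm{Mod}^0(M)\to\mathrm{Out}(\pi)\times\prod_i\mathrm{Mod}(P_i)$$
has kernel $R$. The target is residually finite by [AMS] and Proposition 3.1. Nontrivial elements of $R$ are detectable by Theorem 5.1.

**Step 2: $\mathrm{Mod}(M)$ is VF.** Choose a finite-index subgroup $\Gamma\le\mathrm{Mod}^0(M)$ that meets $R$ trivially and acts trivially on $H_1(M;\mathbb F_3)$. Let $K=\Gamma\cap\ker\Psi$. Then $\Gamma/K$ has finite index in $\prod\mathrm{Mod}(P_i)$, so it is VF. By Lemma 2.1(b), it suffices to show that $K$ is tame. By Proposition 4.2, $K$ is identified with a finite-index subgroup of $O$.

We use the spine of the outer space of $\pi$ relative to the $G_i$. For $n=0$ it is due to Culler and Vogtmann [CV]. For $n\ge1$ it is constructed in [GL, §4], where the $G_i$ need not be freely indecomposable. It has the following properties.

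- It is a contractible simplicial complex on which $O$ acts with finitely many orbits of simplices.
- Its vertices are minimal $\pi$-trees $T$ with trivial edge stabilizers whose nontrivial vertex stabilizers are exactly the conjugates of the $G_i$. The finite graph $T/\pi$ has one marked vertex for each $i$, of some valence $d_i\ge1$. Its other vertices have valence at least 3.
- Its simplices are chains of trees related by equivariant collapses. So the stabilizer of a simplex has finite index in the stabilizer of its largest tree.
- The subgroup of $O$ that fixes $T$ and acts trivially on $T/\pi$ is $\prod_i\big(G_i^{d_i}/Z(G_i)\big)$ ([GL, §5], [Le, §§2–3]).

An element of $K$ fixing $T$ induces an automorphism of $T/\pi$. This automorphism fixes the marked vertices and acts trivially on $H_1(T/\pi;\mathbb F_3)$. By Minkowski's lemma it acts trivially on $H_1(T/\pi;\mathbb Z)$. Attach a loop at each marked vertex and extend by the identity. All valences are now at least 3, and an automorphism of such a graph that acts trivially on $H_1$ is the identity.

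So each simplex stabilizer in $K$ has finite index in some group $\prod_i\big(G_i^{d_i}/Z(G_i)\big)$. It is tame by Lemma 2.3(b). Hence $K$ is tame by Lemma 2.1(a).

**Step 3: marked points and balls.** Let $M$ be any connected manifold without boundary spheres. Every element of $Z(\pi)$ is a trace. This follows from Lemma 2.3(a) for irreducible $M$, from rotation for $S^1\times S^2$, and from $Z(\pi)=1$ in the other cases. So (3) holds, and its embedding shows that $\mathrm{Mod}(M,x)$ is residually finite.

The groups $\pi$ and $\pi/Z(\pi)$ are tame. For prime $M$, the group $\pi$ is finite or of type F, and $\pi/Z(\pi)$ is trivial or covered by Lemma 2.3(b). Otherwise apply Lemma 2.1(a) to a Bass–Serre tree. By (3) and Lemma 2.1(b), $\mathrm{Mod}(M,x)$ is VF.

The kernel of $A(M)\to\mathrm{Mod}(M,x)$ is $\langle z\rangle$. For $S^3$ and $S^1\times S^2$ both groups are finite. In the other cases $z$ is trivial or detectable, by Proposition 3.2 and Theorem 5.1. So $A(M)$ is residually finite, and it is VF by Lemma 2.1(b). This proves Theorem C.

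**Step 4: boundary spheres.** Suppose $\partial M$ contains $m\ge1$ spheres. Let $\widehat M$ be obtained by capping them off. Then $\mathrm{Mod}(M)$ is the mapping class group of $\widehat M$ with $m$ unordered interior marked points. Let $x$ be one of them, and let $\Gamma_m$ be the finite-index subgroup fixing each point.

The group $\Gamma_m$ is the fundamental group of the Borel construction for the action of $\mathrm{Diff}^+(\widehat M,x)$ on the space of ordered configurations of $m-1$ points in $\operatorname{int}\widehat M\setminus\{x\}$. The inclusion of this space in $\widehat M^{m-1}$ is equivariant. It is an isomorphism on $\pi_1$, because the removed interior sets have codimension 3. So the two Borel constructions have the same fundamental group. The second has a section, given by the fixed point $(x,\dots,x)$. Therefore
$$\Gamma_m\cong\pi^{m-1}\rtimes\mathrm{Mod}(\widehat M,x).$$

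By Mal'cev's theorem, a split extension with finitely generated residually finite kernel and residually finite quotient is residually finite. So $\Gamma_m$ is residually finite by Step 3.

Since $\pi$ is finitely generated, tame and residually finite, it has a characteristic finite-index subgroup $\pi'$ of type F. Let $\Gamma'\le\mathrm{Mod}(\widehat M,x)$ be a finite-index subgroup of type F. Then $(\pi')^{m-1}\rtimes\Gamma'$ has type F and has finite index in $\Gamma_m$.

This proves Theorem A. Corollary B follows because $\mathcal R(M)$ is finite. ∎

**Remark.** The splitting theorem of [BBP] extends to general $M$ only after passing to finite index. For $M=T^3\#T^3$, the proofs above show that the kernel of $\mathrm{Mod}(M)\to\mathrm{Out}(\pi)$ is $\{1,t_1\}$, with $t_1\ne1$. Let $a\in A(T^3)$ be obtained from $\mathrm{diag}(-1,-1,1)$ by undoing the half-turn near the origin. Then $a^2=z$. So $\iota_1(a)$ induces an involution in $\mathrm{Out}(\pi)$ whose two lifts both have order 4.
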